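\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{add}[thm]{Addendum}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Spt}{Spt}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Et}{Et}
\DeclareMathOperator{\id}{id}
\newcommand{\CMon}{\mathrm{CMon}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Full}{\mathbf F}
\newcommand{\lra}{\longrightarrow}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title{Realizing connective spectra by ample groupoids}
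\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
X.~Li has attached to each ample groupoid a connective spectrum, which
governs the homology of its topological full group. We determine the range
of this invariant. Every connective spectrum with countable homotopy groups
comes from an amenable, effective, purely infinite minimal groupoid on the
Cantor set. For $k\geq2$, the spectra of strongly connected $k$-graphs are
exactly those of dimension at most~$k$. In particular, every simply
connected infinite loop space with countable homotopy groups has the
homology of a simple topological full group. We also show that every
connected infinite loop space with countable homotopy groups is the plus
construction of an elementary amenable group. The method adapts the cubical
treatment of subtraction in the ring completion of Baas, Dundas, Richter
and Rognes.
\end{abstract}

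\maketitle

\section{Introduction and main result}

Behind the homology of a topological full group there is a spectrum.
Szymik and Wahl \cite{SW} proved that Thompson's group $V$ is acyclic by
comparing the Higman--Thompson groups with the infinite loop spaces of
Moore spectra. Li \cite{Li} then attached to every ample groupoid $G$ a
permutative category of compact open bisections, and hence a connective
spectrum $K(G)$. The homology of $K(G)$ is the groupoid homology of $G$,
and under mild hypotheses the base point component $\Omega^\infty_0K(G)$
has the homology of the topological full group $\Full(G)$. Which spectra
arise in this way?

Several neighbouring realization problems have been solved. Thomason
\cite{Th2} and Mandell \cite{Man} obtain all connective spectra from
symmetric monoidal categories, but their constructions rely on
non-invertible morphisms. Ramzi, Sosnilo and Winges \cite{RSW} obtain all
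spectra from stable $\infty$-categories. A discrete group $\Gamma$ is an
ample groupoid with spectrum $\Sigma^\infty_+B\Gamma$, so the theorem of
Kan and Thurston \cite{KT} provides unreduced suspension spectra, although
with no control over amenability. On the dynamical side there are groupoid
models with prescribed operator $K$-groups \cite{Sp}, \cite{ES},
\cite{DPS}, and there are methods for computing groupoid homology
\cite{FKPS}, \cite{LM}. These invariants do not determine the spectrum. To
our knowledge the range of $K(G)$ has been unknown, even with no conditions
imposed on~$G$.

We show that only the evident restrictions apply, even for groupoids with
strong dynamical properties. The following terms are needed for the
statement.

\begin{defn}
An \emph{ample groupoid} is an \'etale groupoid $G$ with locally compact,
totally disconnected unit space $G^0$. Ours will always be Hausdorff and
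second countable. It is \emph{effective} if the interior of its isotropy is
$G^0$. It is \emph{purely infinite minimal} if for all compact open
$U,U'\subseteq G^0$ with $U'\neq\varnothing$, some compact open bisection
has source $U$ and range contained in~$U'$. For compact $G^0$, the
\emph{topological full group} $\Full(G)$ consists of the compact open
bisections with source and range~$G^0$.

A connective spectrum $X$ is \emph{countable} if its homotopy groups, or
equivalently its integral homology groups, are countable. It has
\emph{dimension at most $k$} if $H_k(X)$ is free and $H_j(X)=0$ for $j>k$.
\end{defn}

\begin{thm}\label{thm:main}
Let $X$ be a countable connective spectrum. There is an ample groupoid $G$,
with unit space the Cantor set, such that
\begin{enumerate}
\item $K(G)\simeq X$,
\item $G$ is amenable, effective and purely infinite minimal, and
\item $H_*(G)\cong H_*(X)$ and $H_*(\Full(G))\cong H_*(\Omega_0^\infty X)$,
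and $\Full(G)$ is simple if $\pi_1X=0$.
\item If $X$ has dimension at most $k$, where $2\leq k<\infty$, then $G$
can be chosen as the restriction, to a compact open set, of the path
groupoid of a strongly connected row-finite $k$-graph without sources.
\end{enumerate}
\end{thm}

The hypotheses are necessary. The spectrum $K(G)$ is always countable and
connective, and for a groupoid as in~(4) it has dimension at most $k$. If
we give up minimality, the groups themselves can be made amenable.

\begin{add}\label{add:main}
Let $X$ be a countable connective spectrum. There is a countable elementary
amenable group $\Gamma$ and an acyclic map $B\Gamma\to\Omega_0^\infty X$.
Thus $B\Gamma^+\simeq\Omega^\infty_0X$.
\end{add}

Some special cases may indicate the scope of these results.

\begin{itemize}
\item For a countable abelian group $A$ and $n\geq2$, the spectrum
$\Sigma^nHA$ gives a simple topological full group with the homology of
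$K(A,n)$.
\item The spectrum $ku$ gives a simple topological full group with the
homology of $BU$, and an elementary amenable group whose plus construction
is $BU$.
\item For every countable ring $R$, the space $BGL(R)^+$ is the plus
construction of an elementary amenable group.
\item The spectrum $H\Z$ gives a groupoid whose homology is nonzero in
infinitely many degrees, but whose full group is acyclic.
\end{itemize}

We make no claim that the groups are finitely generated, and we do not
treat minimal groupoids with invariant measures.

\subsection{Outline of proof}
A $k$-graph amounts to $k$ coherently commuting matrices of finite sets,
and its spectrum is the associated Koszul construction. The attaching maps
of $X$, however, involve signs and higher homotopies, and finite sets
cannot be subtracted. One could represent a difference by a pair of sets
and multiply out by the rule $(a-b)(c-d)=(ac+bd)-(ad+bc)$. This is the
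phony multiplication of \cite{Th1}, and it loses the coherence that
determines the stable homotopy type.

Baas, Dundas, Richter and Rognes \cite{BDRR} overcome the corresponding
difficulty for rig categories. They model negatives by the cone on a
diagonal, a diagram of shape $\Q=(-\gets0\to+)$. Each new factor receives a
direction of its own in $\Q^n$, so that the terms of a product occupy
different positions in a cube and never have to be added. The dimension is
raised by extension by zero. We use these devices to turn a spectrum into a
graph, with one colour for each direction of the cube.

First we resolve $X$ by a $\Q^n$-shaped diagram of matrices of finite sets.
Next we construct a single directed graph $D$ over $\Q$, built from cones
on diagonals, whose Koszul construction computes pushouts. Spreading the
resolution over $D^n$ gives a higher-rank graph with spectrum $X$. Its only
cycles are composed of loops, and this is the source of the amenable
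groups. Finally we add edges of one colour to make the graph strongly
connected. The new edges form a map that factors through a graph with
contractible spectrum, so the homotopy type is unchanged.

\subsection{Plan}
Section~\ref{sec:graphs} identifies the spectrum of a higher-rank graph.
The resolution is constructed in section~\ref{sec:cubes} and converted to a
graph in section~\ref{sec:theta}. Section~\ref{sec:connect} supplies the
extra edges, and section~\ref{sec:final} completes the proofs of
Theorem~\ref{thm:main} and Addendum~\ref{add:main}.

Diagrams, limits and colimits of spaces, $E_\infty$-monoids and spectra are
understood in the $\infty$-categorical sense. We write $\N^\infty$ and
$\Z^\infty$ for the finitely supported sequences.

\section{Higher-rank graphs and their spectra}\label{sec:graphs}

\subsection{Matrices of finite sets}
Let $\CMon$ be the $\infty$-category of $E_\infty$-monoids in spaces. It
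contains the symmetric monoidal groupoids as a full subcategory. We write
$\Spt$ for the group completion functor to spectra, left adjoint to
$\Omega^\infty$. By \cite{GGN}, finite sums and products agree in $\CMon$,
and there is a closed tensor product for which $\Spt$ and the free functor
from spaces are symmetric monoidal. The unit is the groupoid $\E$ of finite
sets.

For a set $V$ let $\E[V]=\bigoplus_V\E$, the groupoid of finite sets over
$V$. Its spectrum is the wedge of spheres $\Sph[V]$. Let
$\Mat\subset\CMon$ be the full subcategory of the $\E[V]$ with $V$
countable. This is a $(2,1)$-category. A map $\E[V]\to\E[V']$ is a
$V\times V'$-matrix of finite sets, with finitely many nonempty entries in
each row, and a homotopy is a matrix of bijections. In particular, two maps
are homotopic if their matrices of cardinalities agree.

\subsection{Graphs as diagrams}
Let $1\leq k\leq\infty$. A \emph{$k$-graph} \cite{KP}, \cite{BSV} is a
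countable category $\Lambda$ with a degree functor $d\colon\Lambda\to\N^k$,
such that each path (morphism) of degree $m+n$ factors uniquely as a path
of degree $m$ followed by one of degree $n$. We read paths from left to
right, so our initial vertex is the range in \cite{KP}. The paths of degree
$n$ form the set $\Lambda^n$. Those whose degree is the $i$-th unit vector
are the edges of \emph{colour}~$i$. Let $M^n(v,w)$ be the number of paths
of degree $n$ from $v$ to $w$, and let $M_i$ be the adjacency matrix of
colour~$i$.

All our graphs are \emph{row-finite}, meaning that each row of each $M^n$
has finite sum. A graph has \emph{no sources} if these sums are nonzero,
and is \emph{strongly connected} if there is a path from any vertex to any
other.

Unique factorization says that concatenation gives associative and unital
bijections $\Lambda^m\times_{\Lambda^0}\Lambda^n\cong\Lambda^{m+n}$. Hence
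a $k$-graph is the same thing as a functor $B\N^k\to\Mat$, where $B\N^k$
has a single object; compare \cite{FS}. By a \emph{map of $k$-graphs} we
mean a natural transformation of such functors. It is a matrix of finite
sets that intertwines the two actions up to coherent bijections. We need
two formal observations.

\begin{enumerate}
\item[(G1)] The category $B\N$ is free on one arrow. Thus an $(l+1)$-graph
is a pair $(\Delta,\mu)$, consisting of an $l$-graph and an endomorphism.
Likewise, a row-finite matrix of natural numbers that intertwines the
adjacency matrices of two $1$-graphs lifts to a map of $1$-graphs.
\item[(G2)] Suppose given countably many maps $\Delta\to\Delta_j$, such
that each vertex of $\Delta$ has a nonzero row in only finitely many of
them. Placing the matrices and their coherence bijections side by side
gives a map $\Delta\to\bigoplus_j\Delta_j$.
\end{enumerate}

\begin{defn}
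The \emph{Koszul spectrum} of a functor $\Lambda\colon B\N^k\to\CMon$ is
$$
\Kos\Lambda=\colim_{B\N^k}\Spt\Lambda\,.
$$
\end{defn}

The functor $\Kos$ preserves colimits, and takes external tensor products
$\boxtimes$ to smash products. In the situation of (G1), $\Kos(\Delta,\mu)$
is the cofibre of $1-\Kos\mu$. For a $k$-graph $\Lambda$, the homology of
$\Kos\Lambda$ is that of the Koszul complex of the operators $1-M_i$ on
$\Z[\Lambda^0]$. So $\Kos\Lambda$ has dimension at most $k$ when $k$ is
finite.

\subsection{The path groupoid}
Let $G$ be an ample groupoid and $U$ a compact, metrizable, totally
disconnected space. Let $\Et(U,G)$ be the groupoid whose objects are the
local homeomorphisms $p\colon U\to G^0$. A morphism $p\to p'$ is a
continuous map $U\to G$ with source $p$ and range $p'$. Letting $U$ vary
through homeomorphisms, we obtain a groupoid $\B(G)$ of pairs $(U,p)$,
which is symmetric monoidal under disjoint union. Each object is a finite
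sum of compact open subsets of $G^0$, and the morphisms between such sums
are matrices of compact open bisections. Thus $\B(G)$ is equivalent to the
permutative category of \cite{Li}, and
$$
K(G)=\Spt\B(G)\,.
$$
Since $\B(G)$ has a countable skeleton, $K(G)$ is countable.

Let $\Lambda$ be a $k$-graph without sources. Its space of infinite paths
$\partial\Lambda=\lim_n\Lambda^n$ has a basis of nonempty compact open
cylinders $[\lambda]=\{\lambda z\}$. For $x\in\partial\Lambda$ we write
$x(0,n)$ for the initial segment of degree $n$, $x(n)$ for the last vertex
of this segment, and $\sigma^nx$ for the rest of the path. The \emph{path
groupoid} \cite{KP} is
$$
G_\Lambda=\{(x,m-n,y)\mid\sigma^mx=\sigma^ny\}
\subseteq\partial\Lambda\times\Z^k\times\partial\Lambda\,.
$$
A basis is given by the bisections $\{(\alpha z,d(\alpha)-d(\beta),\beta
z)\}$, where $\alpha$ and $\beta$ end at the same vertex. The cocycle
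$G_\Lambda\to\Z^k$ has an AF kernel and an amenable target, so $G_\Lambda$
is amenable by \cite{ReW}.

The next result lifts the homology computation of \cite{FKPS} to spectra.
Like that computation, it passes through the skew product.

\begin{prop}\label{prop:kos}
If $\Lambda$ has no sources, then $K(G_\Lambda)\simeq\Kos\Lambda$.
\end{prop}

\begin{proof}
Let $H$ be the skew product of $G=G_\Lambda$. This is the \'etale
equivalence relation on $\partial\Lambda\times\Z^k$ generated by
$(x,n)\sim(\sigma^mx,n+m)$. Let $m\in\Z^k$ act on $H$ by translation by
$-m$. The projection $H\to G$ is invariant and \'etale.

We first show that $\B(H)_{h\Z^k}\to\B(G)$ is an equivalence in $\CMon$.
By compactness, $\B$ takes disjoint unions of groupoids to sums. The source
is therefore the realization of the bar construction
$[r]\mapsto\B((\Z^k)^r\times H)$, and this may be computed on underlying
spaces. Everything lies over the groupoid of spaces $U$ and homeomorphisms.
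On the fibres over $U$ we find the map
$$
\bigl|\,[r]\mapsto C(U,\Z^k)^r\times\Et(U,H)\,\bigr|\lra\Et(U,G)\,.
$$
This is an equivalence, because $\Et(U,H)\to\Et(U,G)$ is a principal
covering of groupoids with group $C(U,\Z^k)$.

For a finite set $A$ over $\Lambda^0$ and $n\in\Z^k$, let $j_n(A)$ be the
space of pairs $(a,x)$, with $a\in A$ and $x$ an infinite path starting at
the vertex of $a$. The map $(a,x)\mapsto(x,n)$ makes it an object of
$\B(H)$. Concatenation gives isomorphisms
$$
j_{n+m}(A\times_{\Lambda^0}\Lambda^m)\cong j_n(A)\,.
$$
They are coherent, since concatenation is associative and a morphism of
$\B(H)$ is determined by its underlying homeomorphism. Thus $j_0$ is
$\N^k$-equivariant. It extends to a $\Z^k$-equivariant map
$$
j\colon\colim_{n\in\Z^k}\E[\Lambda^0]\lra\B(H)
$$
from the left Kan extension along $B\N^k\to B\Z^k$. Here the colimit is
over a directed poset, and $j$ restricts to $j_n$ at stage $n$.

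Each object of $\B(H)$ is a finite sum of cylinders, so $j$ is essentially
surjective. It is faithful because cylinders are nonempty. To see that it
is full, consider a morphism $j_n(A)\to j_n(A')$, written
$(a,x)\mapsto(a',x')$. By compactness there is a single $m_0$ with
$\sigma^{m_0}x=\sigma^{m_0}x'$ throughout. The locally constant function
$(a',x'(0,m_0))$ depends only on $(a,x(0,m))$, for some $m\geq m_0$, and
then so does $(a',x'(0,m))$. Hence the morphism comes from a bijection at
stage $n+m$. So $j$ is an equivalence, and we conclude by taking homotopy
orbits and applying $\Spt$.
\end{proof}

\begin{lem}\label{lem:dynamics}
Let $\Lambda$ be strongly connected and without sources. Suppose that the
matrices $M^n$, for $n\in\N^k$, are pairwise distinct, and that at least
two edges of colour~$1$ start at each vertex. Then $G_\Lambda$ is effective
and purely infinite minimal. Each nonempty compact open set of units is a
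Cantor set, and restricting to it does not change the spectrum.
\end{lem}

\begin{proof}
If $G_\Lambda$ is not effective, there are paths $\alpha$ and $\beta$ of
degrees $m\neq n$, ending at a vertex $w$, with $\alpha z=\beta z$ for all
$z\in[w]$. Applying $\sigma^{m+n}$ shows that $\sigma^n=\sigma^m$ on $[w]$.
Every infinite path is a shift of one in $[w]$, so $\sigma^m=\sigma^n$
everywhere. Counting the preimages in $[v]$ of a point of $[v']$ gives
$M^m(v,v')=M^n(v,v')$, a contradiction.

Every cylinder contains arbitrarily many disjoint cylinders, so there are
no isolated points. By strong connectivity these can be shrunk so that
their defining paths end at any prescribed vertices. Hence any finite
disjoint union of cylinders can be moved into any given cylinder. This also
shows that the fully faithful functor $\B(G_\Lambda|_U)\to\B(G_\Lambda)$ is
essentially surjective, for each nonempty compact open $U$.
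\end{proof}

\section{A cubical resolution of connective spectra}\label{sec:cubes}

Cubes of matrices of finite sets were used to construct Khovanov spectra in
\cite{LLS}. Here we go from a spectrum to a cube, by a cubical variant of
the method of hypercoverings.

\subsection{Full diagrams}
Let $\Q$ be the poset $(-\gets0\to+)$. Then $\Q^k$ is the poset of faces of
$[-1,1]^k$, ordered by reverse inclusion, and the dimension of a face is
its number of zeros. As in \cite{BDRR} we embed $\Q^k$ in $\Q^{k+1}$ by
$q\mapsto(q,+)$. Let $\Q^\infty$ be the union. We write $\mathbf0$ for the
initial object of $\Q^k$, and $\partial\Q^k$ for its complement.

Call a diagram of spaces $T$ on $\Q^k$ \emph{full} if
$T(q)\to\lim_{q'>q}T(q')$ is surjective on $\pi_0$ for every $q$. For a
vertex $q$ of the cube this says that $T(q)$ is nonempty.

\begin{lem}\label{lem:full}
The colimit of a full diagram on $\Q^k$ is nonempty, and its reduced
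homology vanishes in degrees less than~$k$.
\end{lem}

\begin{proof}
Suppose first that $T$ takes values in sets. Its colimit is a cube complex
$|T|$ over $[-1,1]^k$, with one cell over the face $q$ for each element of
$T(q)$. Fullness says that each section over the boundary of a face extends
over that face. The case $k=0$ is clear, and we use induction.

Fixing the last coordinate gives diagrams $T^-$, $T^0$ and $T^+$ on
$\Q^{k-1}$, and $|T|$ is the double mapping cylinder of
$|T^-|\gets|T^0|\to|T^+|$. The diagrams $T^\pm$ are clearly full. So is
$T^0$, since a section over $\partial q\times[-1,1]$ extends first over the
two ends and then over $q\times[-1,1]$.

Choose a section $[-1,1]^{k-1}\to|T^-|$. Define a map
$|T^+|\times\{\pm1\}\to|T|$ by the inclusion at $+1$, and by the projection
to $[-1,1]^{k-1}$ followed by this section at $-1$. By fullness it extends,
cell by cell, to a map $|T^+|\times[-1,1]\to|T|$ over $[-1,1]^k$. Hence the
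inclusion of $|T^+|$ is null-homotopic, and by symmetry so is that of
$|T^-|$. The Mayer--Vietoris sequence now embeds $\tilde H_j|T|$ in $\tilde
H_{j-1}|T^0|$, which is zero for $j<k$.

In general, represent $T$ by a Reedy fibrant diagram of simplicial sets.
Its matching maps are Kan fibrations that are surjective on components, so
they are surjective in each simplicial degree $p$. Thus each diagram of
sets $T_p$ is full. The claim follows from the homology spectral sequence
of the simplicial space $[p]\mapsto|T_p|$.
\end{proof}

\subsection{The resolution}

\begin{prop}\label{prop:resolution}
Let $X$ be a countable connective spectrum. There is a diagram
$F\colon\Q^\infty\to\Mat$ over $\Omega^\infty X$, with all values nonzero,
such that for each finite $k$ the map
$$
X_k:=\colim_{\Q^k}\Spt F\lra X
$$
has $(k+1)$-connective cofibre. In particular, $\colim_kX_k\simeq X$.
\end{prop}

\begin{proof}
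We construct $F$ in $\CMon_{/\Omega^\infty X}$ by induction on the
dimension of the faces. Given $q$, form the finite limit
$F^\partial(q)=\lim_{q'>q}F(q')$ in this slice category. Its underlying
space is a finite limit of spaces with countably many components and
countable homotopy groups, so $V(q)=\pi_0F^\partial(q)$ is countable. Put
$F(q)=\E[V(q)]$, and map it to $F^\partial(q)$ by choosing a point in each
component. This extends the diagram over $q$.

For $r\geq0$, the homotopy fibres of $F(q)^r$ over any point of
$(\Omega^\infty X)^r$ form a full diagram. Indeed, fibres and products
commute with limits, and they preserve surjectivity on $\pi_0$. Colimits of
spaces are stable under base change, so Lemma~\ref{lem:full} applies to the
homotopy fibres of
$$
A(r):=\colim_{q\in\Q^k}F(q)^r\lra(\Omega^\infty X)^r\,,
$$
where the colimit is formed in spaces. After applying $\Sigma^\infty_+$,
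this map therefore has $(k+1)$-connective cofibre.

Now $\CMon$ is a reflective subcategory of the functors from finite pointed
sets to spaces, and the reflection of $A$ is $\colim_{\Q^k}F$. Reflection
followed by $\Spt$ preserves colimits and takes values in connective
spectra. It therefore factors as the pointwise functor $\Sigma^\infty_+$,
followed by a colimit preserving functor $\Phi$ on diagrams of spectra. The
pointwise connective diagrams are generated under colimits and extensions
by suspension spectra of representables, so $\Phi$ preserves connectivity.
Applying $\Phi$ to the diagram of cofibres above proves the claim.
\end{proof}

\subsection{Negative entries}
To obtain a spectrum of dimension $k$ exactly, we must discard the
superfluous top cells of $X_k$. This calls for integral combinations of
attaching maps.

A diagram of spectra on $\Q^k$ that is concentrated at one face of
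dimension $j$ has as colimit the $j$-fold suspension of its value. Hence,
for $k\geq1$ and $F\colon\Q^k\to\Mat$ with $F(\mathbf0)=\E[V]$, there is a
natural cofibre sequence
$$
\Sigma^{k-1}\Sph[V]\overset{\varphi}\lra\colim_{\partial\Q^k}\Spt F
\lra\colim_{\Q^k}\Spt F\,,
$$
and the middle term has cells in dimensions less than $k$ only. We call
$\varphi$ the \emph{attaching map} of~$F$.

\begin{lem}\label{lem:negative}
Let $B$ be countable and let $g\colon\Z[B]\to\Z[V]$ be any homomorphism,
viewed as a map of wedges of $(k-1)$-spheres. There is a diagram
$F^g\colon\Q^k\to\Mat$ such that $\colim\Spt F^g$ is the cofibre of
$\varphi g$. On $\partial\Q^k$ it contains $F$ as a summand.
\end{lem}

\begin{proof}
Write $g=g^+-g^-$, where $g^\pm$ are row-finite matrices of natural
numbers, and lift these to maps $\E[B]\to\E[V]$. Let $T$ be the diagram
with value $\E[B]$ at $\mathbf0$ and at one facet, with the identity map
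between them, and with value zero elsewhere. Its colimit is zero, so its
attaching map $\epsilon$ is an equivalence. Obtain $F^g$ from $F\oplus T$
by precomposing, at the initial object, with
$$
\begin{pmatrix}g^+&g^-\\ \id&\id\end{pmatrix}\colon
\E[B]\oplus\E[B]\lra\E[V]\oplus\E[B]\,.
$$
The attaching map of $F^g$ is $\left(\begin{smallmatrix}\varphi g^+&\varphi
g^-\\ \epsilon&\epsilon\end{smallmatrix}\right)$. In spectra we may
subtract the second column from the first and then cancel $\epsilon$, which
leaves $\varphi g$.
\end{proof}

\begin{prop}\label{prop:exact}
If the countable connective spectrum $X$ has dimension at most $k$, where
$k\geq1$, then $X\simeq\colim\Spt F'$ for a nonzero diagram
$F'\colon\Q^k\to\Mat$.
\end{prop}

\begin{proof}
Restrict the resolution $F$ to $\Q^k$ and put
$X_\partial=\colim_{\partial\Q^k}\Spt F$. Let $C$ be the cofibre of
$X_\partial\to X$. The cofibre sequence $\Sigma^k\Sph[V]\to C\to X/X_k$
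shows that $C$ is $k$-connective and that $\Z[V]\to H_k(C)$ is onto. The
groups $H_j(C)$ vanish for $j>k$. In the exact sequence
$$
0\to H_k(X)\to H_k(C)\to H_{k-1}(X_\partial)
$$
the outer groups are free, so $H_k(C)\cong\Z[B]$ is free. Choose a section
$g\colon\Z[B]\to\Z[V]$. The resulting map $\Sigma^k\Sph[B]\to C$ is a
homology isomorphism of connective spectra, hence an equivalence. Thus $X$
is the cofibre of $\varphi g$, and we take $F'=F^g$.
\end{proof}

\section{The graph of a cubical diagram}\label{sec:theta}

\subsection{One direction}
We define a $1$-graph $D$ whose vertices have integer \emph{levels}. At
each level $n\leq0$ there are four vertices $a$, $a'$, $c_-$, $c_+$. At
each level $n\geq1$ there are five vertices $b$, $e_-$, $e'_-$, $e_+$,
$e'_+$. Let $t$ be the matrix that raises the level by one and preserves
names, except that at level~$0$ it is given by
$$
c_-\mapsto e_-+e'_-\,,\qquad c_+\mapsto e_++e'_+\,,\qquad
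a\mapsto b+e_++e'_-\,,\qquad a'\mapsto b\,.
$$
The adjacency matrix of $D$ is $1+t$. The first two formulas are diagonals,
which make $e'_\pm$ a negative of $e_\pm$ in the cokernel of~$t$.

Let $\pi\colon D^0\to\Q$ send $a$, $a'$ and $b$ to $0$, and the other
vertices to their subscripts. No edge leaves the full subgraphs $D_\pm$ on
$\pi^{-1}(\pm)$. The inclusions
$$
\kappa(-)=D_-\lra\kappa(0)=D\longleftarrow D_+=\kappa(+)
$$
therefore define a functor $\kappa$ from $\Q^{op}$ to $1$-graphs. Let $o$
be the vertex $e_+$ of level~$1$.

\begin{lem}\label{lem:kappa}
The diagram $\Kos\kappa$ is equivalent to the constant diagram $\Sph$, by
an equivalence that takes $o$ to~$1$.
\end{lem}

\begin{proof}
In each of the three graphs $t$ is injective on the free abelian group on
the vertices. For $D_\pm$ the cokernel is $\Z$, generated by $e_\pm$ at
level~$1$. For $D$ the relations are $b=0$, $e'_\pm=-e_\pm$ and $e_+=e_-$,
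so the cokernel is again $\Z$. Thus all three spectra are spheres and both
maps are equivalences.
\end{proof}

Let $W$ be the $1$-graph with one vertex $w_n$ at each level $n\in\Z$ and
with adjacency matrix $1+t$, where $tw_n=w_{n+1}$. Since $t$ is invertible,
$\Kos W=0$.

\begin{lem}\label{lem:nu}
Let $D'$ and $D''$ be full subgraphs of $D$ on nonempty unions of fibres
of~$\pi$. There is a map $\nu\colon D'\to D''$ that factors through $W$,
and whose entry at $(u,u')$ is nonzero exactly when the levels of $u$ and
$u'$ differ by at most one.
\end{lem}

\begin{proof}
On each fibre of $\pi$, and hence on $D'$ and $D''$, the matrix $t$ has no
zero row or column. Define $\alpha\colon D'\to W$ by sending a vertex $u$
of level $n$ to $r(u)w_n$. Here $r(u)=1$ for $n\geq1$, while for $n\leq0$
it is the sum of the coefficients of $t^{1-n}u$ in $D'$. Define
$\beta\colon W\to D''$ by sending $w_n$ to the sum of all vertices of level
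$n$ if $n\leq0$, and to $t^n\beta(w_0)$ if $n\geq1$. Both matrices commute
with $t$, and all their entries between vertices of equal level are
positive. Lift $\alpha$, $\beta$ and $t^{-1}+1+t$ by (G1), and put
$\nu=\beta(t^{-1}+1+t)\alpha$.
\end{proof}

\subsection{Several directions}
For $1\leq m<\infty$ and $Y\colon\Q^m\to\Mat$, form the coend
$$
\Theta_mY=\int^{q\in\Q^m}
\bigl(\kappa(q_1)\boxtimes\dots\boxtimes\kappa(q_m)\bigr)\otimes Y(q)
$$
in functors $B\N^m\to\CMon$. If we forget the action, then $\kappa$ is the
sum of representables $\bigoplus_{u\in D^0}\E[\Q(-,\pi u)]$. By the Yoneda
lemma the underlying object of $\Theta_mY$ is
$\bigoplus_{u\in(D^0)^m}Y(\pi u)$. This lies in $\Mat$, so $\Theta_mY$ is
an $m$-graph.

Its vertices are the pairs $(u,y)$, with $y$ a generator of $Y(\pi u)$. We
call $y$ the \emph{seed} of the vertex, and write $\lev_i(u,y)$ for the
level of $u_i$. The adjacency matrices are $M_i=1+t_i$, where
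\begin{equation}\label{eq:ti}
t_i(u,y)=\sum_{u'}\bigl(u',\,Y(\pi u\to\pi u')(y)\bigr)
\end{equation}
and $u'$ is obtained from $u$ by replacing $u_i$ with a term of $tu_i$. One
of these terms lies in the same fibre of $\pi$ as $u_i$, so $t_i$ has no
zero rows. Since $\Kos$ commutes with the coend, Lemma~\ref{lem:kappa}
gives a natural equivalence
\begin{equation}\label{eq:theta}
\Kos\Theta_mY\simeq\colim_{\Q^m}\Spt Y\,.
\end{equation}

For $q\in\Q^m$ let $P_q$ and $I_q$ be the left and right Kan extensions of
$\E$ from $\{q\}$ to $\Q^m$. They take the value $\E$ at the faces $q'\geq
q$ and $q'\leq q$, respectively, and are zero elsewhere. A generator $y$ of
$Y(q)$ determines maps $\E\to Y(q)\to\E$, and hence maps $P_q\to Y\to I_q$.
Both $P_q$ and $I_q$ are external products of diagrams on $\Q$. It follows
that $\Theta_mP_q$ and $\Theta_mI_q$ are external products of $1$-graphs of
the kind in Lemma~\ref{lem:nu}.

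\begin{defn}
Let $m\leq l\leq\infty$. The \emph{block} of rank $l$ associated with $Y$
is the $l$-graph
$$
\Theta Y=\Theta_mY\boxtimes D_+^{\,l-m}\,.
$$
For $l=\infty$, the last factor is the restricted product. Its paths are
the sequences of paths in $D_+$ that are almost all equal to the
vertex~$o$.
\end{defn}

By the K\"unneth theorem and passage to a directed union, the vertex
$(o,o,\dots)$ gives an equivalence $\Sph\simeq\Kos D_+^{\,l-m}$. So
\eqref{eq:theta} also holds for blocks. The extension of $Y$ by zero to
$\Q^{m+1}$ is $Y\boxtimes P_+$, and $\Theta_1P_+=D_+$. Hence, for $m<l$,
extension by zero does not change the block. By the normalization in
Lemma~\ref{lem:kappa}, it is compatible with \eqref{eq:theta} up to
homotopy. Levels are defined in all $l$ directions of a block, and each
$M_i$ has the form $1+t_i$, where $t_i$ has no zero rows.

\subsection{A first realization}

\begin{prop}\label{prop:first}
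Let $X$ be a countable connective spectrum. Let $k=\infty$, or let $2\leq
k<\infty$ and suppose that $X$ has dimension at most $k$. Put $l=k-1$.
There is a $k$-graph $\Lambda_0=(\Delta,\mu)$ without sources, in which
$\mu$ is given colour~$0$, such that
\begin{enumerate}
\item $\Kos\Lambda_0\simeq X$,
\item $\Delta$ is a countable sum of blocks of rank $l$, with infinitely
many seeds in all, and
\item there is a further function $\lev_0\colon\Lambda_0^0\to\Z$ with the
following property. For every $i\geq0$, an edge of colour $i$ preserves
$\lev_j$ for $j\neq i$, and either raises $\lev_i$ by one or is the only
loop of colour $i$ at its vertex.
\end{enumerate}
\end{prop}

\begin{proof}
For finite $k$ take $\Lambda_0=\Theta_kF'$, with $F'$ as in
Proposition~\ref{prop:exact}, and rename the last colour $0$. Forgetting
this colour leaves $\bigoplus_{u\in D^0}\Theta_lF'(-,\pi u)$. The three
claims follow from \eqref{eq:ti} and~\eqref{eq:theta}, and the fact that
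the fibres of $\pi$ are infinite.

For $k=\infty$ let $F_m$ be the restriction to $\Q^m$ of the resolution in
Proposition~\ref{prop:resolution}, and put $\Delta=\bigoplus_{m\geq1}\Theta
F_m$. The extension of $F_m$ by zero is a subdiagram of $F_{m+1}$, and we
let $\mu$ be the sum of the induced inclusions $\Theta F_m\to\Theta
F_{m+1}$. Then $\Kos\Lambda_0$ is the cofibre of $1-\Kos\mu$ on
$\bigoplus_mX_m$. This is the mapping telescope of the $X_m$, which is $X$.
Finally, let $\lev_0$ be equal to $m$ on $\Theta F_m$.
\end{proof}

\section{Connecting the graph}\label{sec:connect}

\begin{prop}\label{prop:connect}
Let $\Lambda_0=(\Delta,\mu)$ be as in Proposition~\ref{prop:first}. There
is an endomorphism $N$ of $\Delta$ such that the $k$-graph
$\Lambda=(\Delta,\mu+N)$ satisfies the hypotheses of
Lemma~\ref{lem:dynamics}, and $\Kos\Lambda\simeq\Kos\Lambda_0$.
\end{prop}

\begin{proof}
List the seeds of all the blocks, without repetition, as $y_1,y_2,\dots$.
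Say that $y_j$ is a generator of $Y_j(q_j)$, where $Y_j$ is the diagram on
$\Q^{m_j}$ defining its block. Choose a nondecreasing sequence of integers
$n_j$ with $m_j\leq n_j\leq l$ and $\sup_jn_j=l$.

Let $|j-j'|\leq1$, put $n=\max(n_j,n_{j'})$, and extend $Y_j$ and $Y_{j'}$
by zero to $\Q^n$. Define $N_{jj'}$ to be the composite
$$
\Delta\lra\Theta Y_j\lra\Theta I_{q_j}
\xrightarrow{\ \nu\boxtimes\dots\boxtimes\nu\boxtimes\id\ }
\Theta P_{q_{j'}}\lra\Theta Y_{j'}\lra\Delta\,.
$$
The outer maps are the projection and the inclusion of a summand. The
second and fourth maps are determined by $y_j$ and $y_{j'}$. The middle map
uses Lemma~\ref{lem:nu} in each of the first $n$ directions. The matrix of
$N_{jj'}$ has the following properties.
\begin{enumerate}
\item[(a)] Its entry from a vertex $(u,y_j)$ to a vertex $(u',y_{j'})$ is
nonzero whenever the levels of $u_i$ and $u_i'$ differ by at most one for
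$i\leq n$, and $u_i=u'_i$ for $i>n$.
\item[(b)] A nonzero entry changes each $\lev_i$, for $i\geq1$, by at most
one.
\item[(c)] The row of $(u,y)$ is zero unless $y_j$ occurs in the image of
$y$ under a structure map of $Y_j$, possibly an identity.
\end{enumerate}

A face has finitely many subfaces, and the structure maps are row-finite.
So by (c), each vertex has a nonzero row in only finitely many of the maps
$\Delta\to\Theta I_{q_j}$. The middle map of $N_{jj'}$ factors through
$W^{\boxtimes n}\boxtimes D_+^{\,l-n}$. Hence (G2) lets us define
$N=\sum N_{jj'}$ as a composite
$$
\Delta\lra\bigoplus_{|j-j'|\leq1}W^{\boxtimes n}\boxtimes D_+^{\,l-n}
\lra\Delta\,.
$$
Since $n\geq1$ and $\Kos W=0$, the Koszul spectrum of the middle term is
zero. Thus $\Kos N$ is null-homotopic, and
$$
1-\Kos(\mu+N)\simeq1-\Kos\mu\,.
$$
Taking cofibres gives $\Kos\Lambda\simeq\Kos\Lambda_0$.

The graph $\Lambda$ has no sources, and $M_1=1+t_1$ provides two edges of
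colour~$1$ at each vertex. For strong connectivity, note that the condition
in (a) is symmetric, so the steps it provides can be reversed. Every fibre
of $\pi$ meets every level. From a vertex with seed $y_j$ we can therefore
step to one with seed $y_{j+1}$, without changing the coordinates beyond
$n_{j+1}$. Given two vertices, choose $J$ larger than the indices of their
seeds, and so large that all their coordinates beyond $n_J$ are equal to
$o$. Move both to vertices with seed $y_J$. These agree beyond $n_J$, so
finitely many steps of $N_{JJ}$ join them.

It remains to show that $M^p$ determines the degree $p=(p_0,p_1,\dots)$.
Fix a vertex $v$, and consider the endpoints of the paths of degree $p$
from $v$, factored with the edges of colour~$0$ first. For $i\geq1$, an
edge of colour $i$ raises $\lev_i$ by zero or one and preserves the other
levels. Both possibilities occur at every vertex. An edge of colour~$0$
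lowers $\lev_1$ by at most one, by (b), and at every vertex some such edge
does lower it, by (a). The least value of $\lev_1$ at an endpoint is thus
$\lev_1(v)-p_0$, which determines $p_0$. For $i\geq1$, the greatest value
of $\lev_i$ at an endpoint is $p_i$ plus a number depending only on $i$,
$v$ and $p_0$. This determines~$p_i$.
\end{proof}

\section{The realization theorems}\label{sec:final}

We recall the results on full groups that we need. For every ample groupoid
one has $H_*(K(G))\cong H_*(G)$ \cite[Theorem~A]{Li}. If $G$ is minimal,
has comparison and has no isolated units, then $H_*(\Full(G))\cong
H_*(\Omega^\infty_0K(G))$ \cite[Theorem~B]{Li}. Purely infinite minimal
groupoids have comparison \cite[\S2.1]{Li}. If $G$ is effective and purely
infinite minimal, with unit space the Cantor set, then the commutator
subgroup of $\Full(G)$ is simple \cite[Theorem~4.16]{Mat}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
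Take $k$ as in (4) if that statement applies, and $k=\infty$ otherwise. Let
$\Lambda$ be the graph of Proposition~\ref{prop:connect}, and let $G$ be
the restriction of $G_\Lambda$ to the cylinder of a vertex. By
Lemma~\ref{lem:dynamics} and Propositions~\ref{prop:kos},
\ref{prop:connect} and~\ref{prop:first},
$$
K(G)\simeq K(G_\Lambda)\simeq\Kos\Lambda\simeq\Kos\Lambda_0\simeq X\,.
$$
The unit space is a Cantor set, and the properties in (2) pass from
$G_\Lambda$ to $G$. The isomorphisms in (3) are now Li's theorems. If
$\pi_1X=0$, then $H_1(\Full(G))=0$. So $\Full(G)$ equals its commutator
subgroup, which is simple.
\end{proof}

For the addendum we return to $\Lambda_0$. The filtration in the following
proof is of the kind familiar for Houghton's groups and their
higher-dimensional relatives \cite{BS}.

\begin{lem}\label{lem:amenable}
The automorphism group of every object of $\B(G_{\Lambda_0})$ is elementary
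amenable.
\end{lem}

\begin{proof}
We may assume that the object $U$ is a finite sum of cylinders of vertices.
We treat its points as infinite paths, regarding the index of the summand
as part of the initial vertex. An automorphism is given by a finite table
of substitutions $\alpha z\mapsto\beta z$, and has \emph{degree}
$d(\beta)-d(\alpha)$ on $[\alpha]$. Say that it is \emph{trivial at} $x$ if
it fixes $x$ and has degree zero there. This happens exactly when
$\alpha=\beta$ in the relevant substitution, so the set of such $x$ is open
and closed.

It suffices to treat a subgroup $\Gamma'$ with a finite symmetric
generating set. Let $S$ be a finite set containing all colours that occur
in the tables of the generators. Choose an integer $h$ that exceeds
$\lev_i$, for all $i\in S$, at the endpoints of all paths in these tables.
By Proposition~\ref{prop:first}(3), $\lev_ix(n)$ depends only on $x$ and
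$n_i$, and is nondecreasing in $n_i$. For $i\in S$ put
$$
h_i(x)=\min\bigl(h,\ \sup\nolimits_n\lev_ix(n)\bigr)\,.
$$
These functions on $U$ are $\Gamma'$-invariant and lower semicontinuous,
and they take finitely many values.

Call $n\in\N^S$ a \emph{cut} of $x$ if $\lev_ix(n)=h_i(x)$ for all $i\in
S$, and $n_i$ is least with this property whenever $h_i(x)=h$. The cuts of
$x$ form a nonempty directed set. Define the \emph{cell} of $x$ to be
$$
\{x'\in[x(0,n)]\mid h_i(x')=h_i(x)\text{ for all }i\in S\}\,,
$$
where $n$ is a cut. Between two cuts a path consists of loops, and these
are unique. Hence the cell does not depend on $n$, and the cells partition
$U$.

Suppose that a generator acts at $x$ by $\alpha z\mapsto\beta z$, with
degree $\delta$. By the choice of $h$ there is a cut $n\geq d(\alpha)$ of
$x$, and $n+\delta$ is then a cut of the image of $x$. By induction, each
$g\in\Gamma'$ has a constant degree $\delta$ on the cell of $x$, and maps
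it onto the cell of $gx$ by substituting $(gx)(0,n+\delta)$ for $x(0,n)$,
for any sufficiently large cut $n$. In particular, if $g$ preserves a cell
and has degree zero on it, then $g$ is trivial on that cell.

Let $U_c$ be the closed invariant set where $\sum_ih_i\leq c$, and let
$\Gamma_c$ be the normal subgroup of elements of $\Gamma'$ that are trivial
on $U_c$. These subgroups form a finite series from $\Gamma'$ to the
trivial group. Let $C$ be the set of cells in $U_c\setminus U_{c-1}$. Each
of them has the form $[x(0,n)]\cap U_c$, so it is open in $U_c$. If
$g\in\Gamma_{c-1}$, the points of $U_c$ where $g$ is nontrivial form a
compact set disjoint from $U_{c-1}$, which therefore meets only finitely
many cells. Recording the permutation of the cells and the degrees gives an
embedding
$$
\Gamma_{c-1}/\Gamma_c\lra
\Bigl(\bigoplus_C\Z^S\Bigr)\rtimes\operatorname{Sym}_{\mathrm{fin}}(C)\,.
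$$
The target is an extension of a locally finite group by an abelian group.
Hence $\Gamma'$ is elementary amenable.
\end{proof}

\begin{proof}[Proof of Addendum~\ref{add:main}]
By Propositions~\ref{prop:kos} and~\ref{prop:first}, we have
$K(G_{\Lambda_0})\simeq X$. Choose objects $U_1,U_2,\dots$ of
$\B(G_{\Lambda_0})$ among which every isomorphism class occurs infinitely
often, and put
$$
\Gamma=\bigcup_n\Aut(U_1\sqcup\dots\sqcup U_n)\,.
$$
This group is countable, and it is elementary amenable by
Lemma~\ref{lem:amenable}. The space $B\Gamma$ is the base point component
of the telescope of $\B(G_{\Lambda_0})$ under addition of the $U_n$. For a
homotopy commutative monoid, the group completion theorem \cite{MS},
\cite{RW} says that the map from this telescope to the group completion is
acyclic. Restricting to base point components gives the required map
$B\Gamma\to\Omega^\infty_0X$.
\end{proof}

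\begin{thebibliography}{BDRR}

\bibitem[BDRR]{BDRR} N.~A. Baas, B.~I. Dundas, B.~Richter and J.~Rognes,
\emph{Ring completion of rig categories}, J. Reine Angew. Math.
\textbf{674} (2013).

\bibitem[BS]{BS} R.~Bieri and H.~Sach, \emph{Groups of piecewise isometric
permutations of lattice points, or finitary rearrangements of
tessellations}, J. London Math. Soc. \textbf{106} (2022).

\bibitem[BSV]{BSV} N.~Brownlowe, A.~Sims and S.~T. Vittadello,
\emph{Co-universal $C^*$-algebras associated to generalised graphs}, Israel
J. Math. \textbf{193} (2013).

\bibitem[DPS]{DPS} R.~J. Deeley, I.~F. Putnam and K.~R. Strung,
\emph{Orbit-breaking in Deaconu--Renault groupoids and models for UCT
Kirchberg algebras}, arXiv:2609.31883.

\bibitem[ES]{ES} S.~Evington and P.~Sibbel, \emph{Principal groupoid models
for stable UCT Kirchberg algebras}, arXiv:2605.30147.

\bibitem[FKPS]{FKPS} C.~Farsi, A.~Kumjian, D.~Pask and A.~Sims, \emph{Ample
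groupoids: equivalence, homology, and Matui's HK conjecture}, M\"unster J.
Math. \textbf{12} (2019).

\bibitem[FS]{FS} N.~J. Fowler and A.~Sims, \emph{Product systems over
right-angled Artin semigroups}, Trans. Amer. Math. Soc. \textbf{354}
(2002).

\bibitem[GGN]{GGN} D.~Gepner, M.~Groth and T.~Nikolaus, \emph{Universality
of multiplicative infinite loop space machines}, Algebr. Geom. Topol.
\textbf{15} (2015).

\bibitem[KT]{KT} D.~M. Kan and W.~P. Thurston, \emph{Every connected space
has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976).

\bibitem[KP]{KP} A.~Kumjian and D.~Pask, \emph{Higher rank graph
$C^*$-algebras}, New York J. Math. \textbf{6} (2000).

\bibitem[LLS]{LLS} T.~Lawson, R.~Lipshitz and S.~Sarkar, \emph{Khovanov
homotopy type, Burnside category and products}, Geom. Topol. \textbf{24}
(2020).

\bibitem[Li]{Li} X.~Li, \emph{Ample groupoids, topological full groups,
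algebraic $K$-theory spectra and infinite loop spaces}, Forum Math. Pi
\textbf{13} (2025); arXiv:2209.08087.

\bibitem[LM]{LM} X.~Li and A.~Miller, \emph{Discretisation and independent
resolutions of ample groupoids}, arXiv:2606.21761.

\bibitem[Man]{Man} M.~A. Mandell, \emph{An inverse $K$-theory functor},
Doc. Math. \textbf{15} (2010).

\bibitem[Mat]{Mat} H.~Matui, \emph{Topological full groups of one-sided
shifts of finite type}, J. Reine Angew. Math. \textbf{705} (2015).

\bibitem[MS]{MS} D.~McDuff and G.~Segal, \emph{Homology fibrations and the
``group-completion'' theorem}, Invent. Math. \textbf{31} (1976).

\bibitem[RSW]{RSW} M.~Ramzi, V.~Sosnilo and C.~Winges, \emph{Every spectrum
is the $K$-theory of a stable category}, arXiv:2401.06510.

\bibitem[RW]{RW} O.~Randal-Williams, \emph{`Group-completion', local
coefficient systems and perfection}, Q. J. Math. \textbf{64} (2013).

\bibitem[ReW]{ReW} J.~N. Renault and D.~P. Williams, \emph{Amenability of
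groupoids arising from partial semigroup actions and topological higher
rank graphs}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem[Sp]{Sp} J.~Spielberg, \emph{Graph-based models for Kirchberg
algebras}, J. Operator Theory \textbf{57} (2007).

\bibitem[SW]{SW} M.~Szymik and N.~Wahl, \emph{The homology of the
Higman--Thompson groups}, Invent. Math. \textbf{216} (2019).

\bibitem[Th1]{Th1} R.~W. Thomason, \emph{Beware the phony multiplication on
Quillen's $\mathcal A^{-1}\mathcal A$}, Proc. Amer. Math. Soc. \textbf{80}
(1980).

\bibitem[Th2]{Th2} R.~W. Thomason, \emph{Symmetric monoidal categories
model all connective spectra}, Theory Appl. Categ. \textbf{1} (1995).

\end{thebibliography}

\end{document}
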